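\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsubsection]{}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\WW}{\mathbb W}\newcommand{\II}{\mathbb I}\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\ts}{\mathsf s}\newcommand{\tens}{\mathsf t}
\newcommand{\Zs}{\hat\Z^\square}\newcommand{\Qs}{\hat\Q^\square}
\newcommand{\gp}{\mathrm{gp}}\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
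\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}

\begin{document}
\title{Moduli of logarithmic abelian varieties with Hodge tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that toroidal compactifications of the integral canonical models of Shimura varieties of Hodge type are fine moduli spaces of log abelian varieties. This extends a theorem of Kajiwara, Kato and Nakayama from PEL type to Hodge type, at all primes of good reduction, including $2$.
\end{abstract}

\section*{Contents}
\noindent\S\ref{s1}. Moduli functors

\noindent\S\ref{s2}. The main theorems

\noindent\S\ref{s3}. Hodge triples in positive characteristic

\noindent\S\ref{s4}. Proofs of the main theorems

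\noindent\S\ref{s5}. Complement

\section*{Introduction}
Kajiwara, Kato and Nakayama \cite{KKN8} showed that, at primes of good reduction, toroidal compactifications of PEL moduli spaces are fine moduli spaces of log abelian varieties. We extend their theorem to all Shimura data $(G,X)$ of Hodge type, for example to those of the groups $\mathrm{GSpin}(n,2)$. Here the integral canonical models (\cite{Kis10}, \cite{KMP}) and their compactifications (\cite{MP}) are defined as normalizations, and the first task is to find a moduli problem. An endomorphism makes sense over any base, whereas a Hodge cycle does not.

Our objects are principally polarized log abelian varieties with a level structure modulo a subgroup of $G$. We impose a condition over Artin rings, where a log abelian variety amounts to a $1$-motif and a monodromy pairing. In characteristic $p$ the condition has two parts. Over the residue field, the $1$-motif should be isogenous to the reduction of a split $1$-motif of CM type which carries the required Hodge cycles. Over the Artin ring, the matrix of its Dieudonn\'e display should lie in $G$. We prove the following over the integers of the reflex field, localized at primes of good reduction.

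(1) This moduli functor is a proper and log smooth log algebraic space in the second sense. Its nondegenerate part is the integral canonical model (Theorem \ref{main1}).

(2) For every compatible family of complete fans, the subfunctor with local monodromies in these fans is a proper and log smooth algebraic space with fs log structure. For fans induced from the Siegel case, it is Madapusi Pera's compactification (Theorem \ref{main2}).

The base may be nonreduced and of characteristic $p$, and $p=2$ is allowed.

A moduli description in characteristic $0$, away from the boundary, is given by Milne \cite{Mi94}. For the open integral models, Imai--Kato--Youcis \cite{IKY} prove a Serre--Tate theorem for odd $p$, and they and Madapusi--Youcis \cite{MY} characterize the models by their syntomic realizations. Inoue \cite{In} and Mao--Wu \cite{MW} extend $p$-adic realizations to the boundary. These works do not identify the compactifications with moduli functors of log abelian varieties. We use the Siegel case of \cite{KKN7} and \cite{KKN8}, the boundary charts of \cite{MP}, and Kisin's results on isogeny classes \cite{Kis17}. Displays with $G$-structure are due to B\"ultel--Pappas \cite{BP} and Lau \cite{Lau21}. Proposition \ref{interior} (2), (3) and the idea of their proof are due to Xu \cite{Xu}, and the use of minimal log structures follows Gillam \cite{Gil}.

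The main new step is to move a boundary point into the interior without changing its deformation theory. We multiply the periods of its $1$-motif by powers of a Teichm\"uller parameter and apply Mumford's construction. The $p$-divisible group is unchanged, and so the theory of the open Shimura variety applies. A related periodicity near the boundary underlies the well-positioned subschemes of Boxer and of Lan--Stroh \cite{LS}.

We do not treat primes of bad reduction or data of abelian type, and our level is assumed to lie in a neat Siegel level.

The functors are defined in Section \ref{s1}. Section \ref{s2} states the theorems and the results which we quote. Section \ref{s3} analyzes the moduli condition in characteristic $p$, and Section \ref{s4} proves representability. In Section \ref{s5} we show that, if the Hodge conjecture holds for CM abelian varieties, the reference to CM lifts can be replaced by algebraic cycles. The other sections are unconditional.

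\section{Moduli functors}\label{s1}
\subsection{$G$, $V$ and $L$}

\begin{para}\label{data}
Let $L$ be a free $\Z$-module of rank $2g$ with a perfect alternating form $\psi$, and let $V=L\otimes\Q$. Fix a Shimura datum $(G,X)$ embedded in the Siegel datum $(\GSp(V),X')$. Let $E\subset\C$ be its reflex field and $d=\dim X$. We regard the compact dual $\check X$ as a variety of Lagrangian subspaces $\Fil^0$.

The group $G$ contains the scalars. The set $X$ is open and closed in $\check X\cap X'$. Indeed, a Hodge structure in this intersection has the $G$-invariant tensors as Hodge classes, so it comes from a homomorphism from the Deligne torus to $G_\R$, and the conjugacy classes of such homomorphisms are open and closed.
\end{para}

\begin{para}
Let $\square$ be a set of primes which does not contain all primes. As in \cite{KKN8}, the subscript $(\square)$ means that the primes outside $\square$ are inverted, $\Zs=\prod_{\ell\notin\square}\Z_\ell$, and $\Qs=\Zs\otimes\Q$. Put $O=O_{E,(\square)}$.

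We assume that the closure of $G$ in $\GL(L\otimes\Z_{(\square)})$ is reductive, and denote it again by $G$. For one prime $p$ and any hyperspecial subgroup of $G(\Q_p)$, such an embedding exists by \cite[2.3.1]{Kis10}, \cite[4.7]{KMP} and Zarhin's trick. The group $G$ is the stabilizer of the family $\ts$ of all $G$-invariant tensors on $L\otimes\Z_{(\square)}$ (\cite[1.3.2]{Kis10}).

Fix a compact open subgroup $\cH\subset G(\Qs)$ which is contained in a neat open subgroup of $\GSp(L\otimes\Zs)$, for instance in the principal congruence subgroup of a level $n\ge3$ prime to $\square$.
\end{para}

\begin{para}
Throughout, $(k,W)$ is either $(\C,\C)$ or $(\bar{\mathbb F}_v,W(\bar{\mathbb F}_v))$ for a prime $v$ of $O$, say above $p$. In the second case $O\subset W$, since $E$ is unramified at $p$. We then identify an algebraic closure of $W[1/p]$ with $\C$ over $E$, and $K$ denotes a finite extension of $W[1/p]$.

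An \emph{Artin ring} is a local $W$-algebra $R$ of finite length with residue field $k$. An \emph{Artin point} of an fs log scheme over $O$ is a morphism to it from $\Spec R$ endowed with an fs log structure. It is a \emph{log point} if $R=k$. Our functors are defined on fs log schemes locally of finite type over $O$, and are evaluated on Artin points and complete local rings by pullback.
\end{para}

\subsection{Log abelian varieties and $1$-motifs}

\begin{para}\label{triples}
Let $M=[Y\to\cG]$ be a $1$-motif, with torus part $\cT$ and abelian part $B$, and with $\dim\cG=g$. A polarization $\lambda$ identifies $Y\otimes\Q$ with the rational character group of $\cT$. Let $\Sym(Y)$ be the group of symmetric $\Z$-valued bilinear forms on $Y$. A form $\mu\in\Sym(Y)\otimes\Q$ defines an operator $N_\mu$ on each realization of $M$: project to $Y$, apply $\mu$, and include the realization of $\cT$. We suppress the Tate twist.

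If $\lambda$ is principal and the base is $\Spec R$, we can multiply $Y\to\cG$ by any $c\in\Sym(Y)\otimes R^\times\subset\Hom(Y,\cT(R))$. We call the result the \emph{twist} $cM$, and write $c^\mu M$ for the twist by $\mu\otimes c$. A compatible system of roots of $c$ identifies the torsion of $M$ with that of $c^\mu M$.

A \emph{triple} $x=(M,\lambda,\eta)$ over a strictly henselian local ring is a polarized $1$-motif with a symplectic similitude $\eta\colon V^\square M\to V\otimes\Qs$. It is \emph{normalized} if $\lambda$ is principal and $\eta(T^\square M)=L\otimes\Zs$. A \emph{quasi-isogeny} of triples respects $\eta$, and respects $\lambda$ up to a positive rational factor. Put
$$\Lambda_x^\Q=\{\mu\in\Sym(Y)\otimes\Q\mid N_\mu\text{ kills }\eta^{-1}(\ts)\}.$$
For normalized $x$, let $\Lambda_x$ be the group of $\mu\in\Sym(Y)$ such that $\eta\exp(N_\mu)\eta^{-1}\in\cH$. It has finite index, prime to $\square$, in $\Lambda_x^\Q\cap\Sym(Y)$. For $x$ over $k$, let $\Def(x)$ be the formal deformation space of $(M,\lambda)$ over $W$. The similitude $\eta$ deforms uniquely.
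\end{para}

\begin{para}\label{logav}
For a compact subgroup $\cH'\subset\GSp(L\otimes\Zs)$, let $\bar\cA_{\cH'}(T)$ be the set of isomorphism classes of principally polarized log abelian varieties $A$ of dimension $g$ over $T$ with an $\cH'$-level structure. On a connected $T$, this is an $\cH'$-orbit of similitudes $T^\square A\cong L\otimes\Zs$ which is stable under the log fundamental group. We allow $\cH'=\cH$. Let $\cA_{\cH'}$ be the nondegenerate part.

Let $T=\Spec R$ be an Artin point, let $P=M_T/\mathcal O_T^\times$, and choose a section $\rho\colon P\to M_T$. Principally polarized log abelian varieties over $T$ correspond to principally polarized log $1$-motifs (\cite[Theorem 3.4 and Section 8]{KKN2}). Such a log $1$-motif has a monodromy pairing $\nu\in\Sym(Y)\otimes P^\gp$, with $\nu(y,y)\in P\setminus\{0\}$ for $y\ne0$. Dividing its periods by $\rho(\nu)$, we get an ordinary $1$-motif $M_\rho$. Every pair $(M_\rho,\nu)$ occurs.

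A choice of roots of $\rho$ identifies $T^\square A$ with $T^\square M_\rho$, and the log fundamental group acts through $\exp(N_\nu)$ (\cite[Section 18]{KKN4}). Thus an element of $\bar\cA_\cH(T)$ is given by a normalized triple $x_\rho$, modulo $\cH$, and a pairing
$$\nu\in\Lambda_{x_\rho}\otimes P^\gp.$$
If we change $\rho$, or pull back to another Artin point, then $x_\rho$ changes by base change and by a twist $c(\nu)$. Here $c$ is a homomorphism from $P^\gp$ to the units which depends only on the log schemes and the sections.
\end{para}

\subsection{Hodge triples}

\begin{para}\label{Gtriple}
Over $\C$ we normalize $N_\mu$ so that twisting by $(e^{2\pi iz})^\mu$ changes $\Fil^0$ into $\exp(zN_\mu)\Fil^0$. For positive definite $\mu$ and $\operatorname{Im}z\gg0$, this is the Hodge filtration of a polarized abelian variety.

A triple $x$ over $\C$ is a \emph{$G$-triple} if there is a similitude $\beta\colon H_1(M,\Q)\to V$ such that:

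(i) $\eta\beta^{-1}\in G(\Qs)$;

(ii) for some positive definite $\mu\in\Lambda_x^\Q$, we have $\beta(\exp(iyN_\mu)\Fil^0)\in X$ for $y\gg0$.

\noindent
The tensors $\tens=\beta^{-1}(\ts)$ are determined by $\eta$. We say that $x$ is \emph{Hodge} if it is also normalized and $(T_\ell M,\tens)\cong(L\otimes\Z_\ell,\ts)$ for all $\ell\in\square$. By changing the lattice, every $G$-triple is quasi-isogenous to a Hodge triple.

A normalized triple over an Artin $\C$-algebra $R$ is \emph{Hodge} if its closed fiber $x$ is Hodge and $\beta(\Fil^0)\in\check X(R)$. Here the de Rham realization is identified with $H_1(M_\C,\Q)\otimes R$. The Hodge deformations of $x$ form a closed formal subscheme $D_x\subset\Def(x)$, isomorphic to the completion of $\check X$ at a point.
\end{para}

\begin{lem}\label{twist0}
For a $G$-triple $x$ over $\C$, condition {\rm(ii)} holds for every positive definite $\mu\in\Lambda_x^\Q$. If $x$ is Hodge, then so is $c^{\mu}x$, for all $c\in\C^\times$, all $\mu\in\Lambda_x^\Q\cap\Sym(Y)$ and all choices of roots of $c$.
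\end{lem}

\begin{proof}
The filtrations $\beta(\exp(N_{\mu'})\Fil^0)$, for $\mu'\in\Lambda_x^\Q\otimes\C$, lie in $\check X$. They lie in $X'$ when $\operatorname{Im}\mu'$ is sufficiently positive. Such $\mu'$ form a connected set, so \ref{data} applies. A change of the roots of $c$ multiplies $\eta$ by an element of $G(\Qs)$.
\end{proof}

\begin{para}\label{hodgep}
Now let $k$ have characteristic $p$. A $G$-triple over $\C$ is \emph{special} if $M=[Y\to0]\oplus B\oplus\cT$ with $B$ of CM type. It then extends over some $O_K$ and has a reduction over $k$. Its tensors give $\ell$-adic tensors $\tens_\ell$ on the reduction for $\ell\neq p$. By Deligne's theorem on Hodge cycles and the crystalline comparison, they also give Frobenius-invariant tensors $\tens_p$ on $\DD(M)[1/p]$, where $\DD$ is the covariant Dieudonn\'e module.

A family $(\tens_\ell)_{\ell\in\square}$ on a normalized triple is \emph{integral} if:

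(i) $(T_\ell M,\tens_\ell)\cong(L\otimes\Z_\ell,\ts)$ for $\ell\in\square\setminus\{p\}$;

(ii) some isomorphism $(\DD(M),\tens_p)\cong(L\otimes W,\ts)$ carries the Hodge filtration to a point of $\check X(k)$.

\noindent
A normalized triple over $k$ is \emph{Hodge} if it receives a quasi-isogeny from the reduction of a special $G$-triple such that the transported tensors are integral. We shall see that these tensors do not depend on the choices.
\end{para}

\begin{para}\label{display}
For an Artin ring $R$, let $\WW(R)=W\oplus\hat W(\mathfrak m_R)$ be the Zink ring. Here $\hat W(\mathfrak m_R)$ consists of the Witt vectors whose coefficients lie in $\mathfrak m_R$ and are almost all zero. Let $\II(R)$ be the kernel of $\WW(R)\to R$. We have the Frobenius $\varphi$ and the divided Frobenius $\varphi_1\colon\II(R)\to\WW(R)$, with $\varphi=\theta\varphi_1$ on $\II(R)$ and $\theta\in p\WW(R)^\times$. The map $\varphi_1$ is the inverse of the Verschiebung, multiplied by a unit if $p=2$. The $p$-divisible groups over $R$ are equivalent to the Dieudonn\'e displays over $R$ (\cite{Zink}, \cite[Theorem A]{Lau14}).

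Choose a cocharacter $\chi$ of $G_W$ with weight decomposition $L\otimes W=L_1\oplus L_0$ and with $L_1\in\check X(W)$. For $b\in\GL(L\otimes\WW(R))$, let $\cP(b)$ be the display on $L\otimes\WW(R)$ with normal decomposition $L_1\oplus L_0$ and structure matrix $b$. That is, the Hodge filtration is $L_1\otimes R$, and $b\circ(1\otimes\varphi)$ equals $F_1$ on $L_1$ and $F$ on $L_0$.

Given \ref{hodgep} (ii), choose the isomorphism there so that the Hodge filtration is $L_1\otimes k$. Then $\DD(M)=\cP(b_0)$ with $b_0\in G(W)$, because $\tens_p$ is Frobenius-invariant. A deformation of $M[p^\infty]$ over $R$ is \emph{$G$-adapted} if it is isomorphic, as a deformation, to the one given by $\cP(b)$ for some $b\in G(\WW(R))$ lifting $b_0$.

A normalized triple over $R$ is \emph{Hodge} if its closed fiber is Hodge and $M[p^\infty]$ is $G$-adapted.
\end{para}

\subsection{Moduli functors without and with fans}

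\begin{para}
Let $\bar F_\cH(T)$ be the set of elements of $\bar\cA_\cH(T)$ such that, at every Artin point of $T$, the triple $x_\rho$ of \ref{logav} is Hodge. By Lemma \ref{twist} below, this does not depend on the choices made in \ref{logav}, and it is enough to consider strict Artin points.
\end{para}

\begin{para}\label{fans}
Consider pairs $(Y,\kappa)$, where $Y$ is a free $\Z$-module and $\kappa\colon L\otimes\Zs\to Y\otimes\Zs$ is a surjection whose kernel contains its annihilator. For $\mu\in\Sym(Y)$, define $N_\mu$ by $\psi(N_\mu a,b)=\mu(\kappa a,\kappa b)$. Let $\Lambda(Y,\kappa)=\{\mu\mid\exp(N_\mu)\in\cH\}$, and let $C(Y,\kappa)$ be the real cone generated by its positive semidefinite elements.

A \emph{compatible family of complete fans} $\Sigma$ assigns to each pair a fan $\Sigma(Y,\kappa)$ of finitely generated rational cones in $C(Y,\kappa)$, such that:

(i) every finitely generated rational cone in $C(Y,\kappa)$ is covered by finitely many members of $\Sigma(Y,\kappa)$;

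(ii) $\Sigma(Y,\kappa h)=\Sigma(Y,\kappa)$ for $h\in\cH$;

(iii) for a surjection $\gamma\colon Y\to Y'$, the fan $\Sigma(Y',\gamma\kappa)$ consists of the members of $\Sigma(Y,\kappa)$ which lie in $C(Y',\gamma\kappa)$.

\noindent
For example, an admissible cone decomposition $\Sigma'$ for $\GSp(V)$, at a level containing $\cH$, \emph{induces} such a family by intersection with the spaces $\Lambda(Y,\kappa)\otimes\R$.

An object over a log point has a pair $(Y,\kappa)$, given by $\eta^{-1}$. Its \emph{monodromy cone} in $C(Y,\kappa)$ is generated by the forms $a(\nu)$, $a\in\Hom(P,\N)$. Let $\bar F_{\cH,\Sigma}\subset\bar F_\cH$ be defined by the condition that, at every log point, the monodromy cone lies in a member of $\Sigma(Y,\kappa)$.
\end{para}

\section{The main theorems}\label{s2}
\subsection{Main results}

Recall from \cite[10.1]{KKN4} that a log algebraic space \emph{in the first sense} is an algebraic space with an fs log structure. One \emph{in the second sense} is an \'etale sheaf which receives a representable, log \'etale surjection of sheaves from one in the first sense.

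\begin{thm}\label{main1}
The functor $\bar F_\cH$ is a proper and log smooth log algebraic space in the second sense over $O$. Its nondegenerate part is the integral canonical model of the Shimura variety of level $\cH\times\prod_{p\in\square}G(\Z_p)$.
\end{thm}

Properness means here that the diagonal is represented by finite morphisms, and that some log modification is a proper log algebraic space in the first sense.

\begin{thm}\label{main2}
For every compatible family $\Sigma$ of complete fans, $\bar F_{\cH,\Sigma}$ is a proper and log smooth log algebraic space in the first sense over $O$. If $\Sigma$ is induced by a smooth admissible decomposition $\Sigma'$, it is the toroidal compactification of \cite{MP}, with the log structure of its boundary.
\end{thm}

\subsection{Results used in the proofs}

\begin{para}\label{siegel}
Let $\cH'\subset\GSp(L\otimes\Zs)$ be neat and open. Then $\bar\cA_{\cH'}$ is a log smooth log algebraic space in the second sense, and its diagonal is represented by finite morphisms. For a smooth admissible decomposition $\Sigma'$, the subfunctor $\bar\cA_{\cH',\Sigma'}$ is the Faltings--Chai compactification (\cite[Theorems 1.6--1.8]{KKN7}, \cite[2.2.1, 2.2.2, 4.3.4]{KKN8}). Over a complete discrete valuation ring with its standard log structure, the log abelian variety given by $(M_\rho,\nu)$ has as generic fiber the abelian variety uniformized by $\rho(\nu)M_\rho$ (\cite[Section 4]{KKN6}).

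We work over $O$. Let $\Sh$ be the Shimura variety in Theorem \ref{main1}. Its complex points are the Hodge triples with $Y=0$, modulo $\cH$. We take $\cH'\supset\cH$ so small that $\cH'\cap G(\Qs)=\cH$ and $\Sh\to\cA_{\cH'}\otimes E$ is a closed immersion (\cite[2.1.2]{Kis10}). Let $\cS$ and $\bar\cS$ be the normalizations of $\cA_{\cH'}$ and $\bar\cA_{\cH',\Sigma'}$ in $\Sh$. Let $\cS_\infty$ be the limit of $\cS$ as $\cH$ shrinks.
\end{para}

\begin{para}\label{kisin}
We use the following facts at a prime $v$ of $O$. They hold also for $p=2$, by \cite{KMP} and \cite{KSZ}.

(K1) (\cite[2.3.5, 2.3.9]{Kis10}, \cite[Section 4 and Appendix A]{KMP}.) The scheme $\cS$ is smooth over $O$ and is the integral canonical model. It is finite and unramified over $\cA_{\cH'}$. The $\ell$-adic Tate modules and the Dieudonn\'e crystal of its abelian scheme carry tensors. So a point $y\in\cS_\infty(k')$, for $k'\supset k$ algebraically closed, gives a normalized triple with integral tensors $\tens(y)$. For any lift of $y$ to characteristic $0$, the crystalline comparison matches $\tens_p(y)$ with the $p$-adic \'etale tensors.

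(K2) (\cite[1.4.4]{Kis17}.) Let $y\in\cS_\infty(k)$, and let $f$ be a quasi-isogeny from its triple to a normalized triple $x$. If $f(\tens(y))$ is integral, then $x$ is the triple of a point of $\cS_\infty(k)$.

(K3) (\cite[2.2.2--2.2.5, 2.3.2]{Kis17}.) For $y\in\cS_\infty(k)$, let $I_y$ be the $\Q$-group of self-quasi-isogenies of $A_y$ which fix $\tens(y)$. For $\ell\ne p$, the group $I_y\otimes\Q_\ell$ is the stabilizer of $\tens_\ell(y)$ in $\mathrm{Aut}_\Q(A_y)\otimes\Q_\ell$. Each maximal torus $T_0\subset I_y$ has a cocharacter whose Galois average at $p$ is the slope cocharacter, and which is conjugate to $\chi$ in the stabilizer of $\tens_p(y)$. For every such cocharacter, there is a special point whose reduction is quasi-isogenous to $A_y$, compatibly with the tensors, such that the action of $T_0$ lifts and the cocharacter defines the Hodge filtration.
\end{para}

\begin{para}\label{mp}
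By \cite[Theorem 4.1.5 and Section 4.3]{MP}, the completion of $\bar\cS$ along a boundary stratum is the completion of a torus embedding of an integral model of a boundary mixed Shimura variety. These charts map to the charts of Faltings--Chai, and the torus torsors have smooth bases. In particular, $\bar\cS$ with its boundary is log smooth over $O$. We use the charts in the following form.
\end{para}

\begin{prop}\label{valuative}
Let $\cV$ be $\C[[\pi]]$, or $O_K$ with uniformizer $\pi$. Let $x$ be a normalized triple over $\cV$, and let $\mu\in\Sym(Y)$ be positive definite. The abelian variety $A$ uniformized by $\pi^\mu M$, with the induced $\lambda$ and $\eta$, lies in $\Sh$ if and only if $\mu\in\Lambda_x^\Q$ and:

{\rm(a)} for $\cV=\C[[\pi]]$, all the truncations of $x$ are Hodge;

{\rm(b)} for $\cV=O_K$, the triple $x\otimes\C$ is Hodge.

\noindent
In case {\rm(a)}, the tensors of $A$ and of $x$ correspond in the $\ell$-adic Tate modules for all $\ell$.
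\end{prop}

\begin{proof}
(a) This restates the description of the boundary over $\C$ (\cite{AMRT}, \cite{Pink}; see \cite[Section 2]{MP} for the comparison with Mumford's construction). A boundary mixed Shimura variety parametrizes Hodge triples $x$. Its period domain is open in $\check X$, so its formal neighborhoods are the $D_x$. Its torus has rational cocharacter space $\Lambda_x^\Q$ and acts by twisting. Every Hodge triple occurs, as the limit of the holomorphic family $q^\mu x$ in $\Sh$. For the last assertion, extend $\eta$ to the full Tate module compatibly with $\tens$, and apply the result with $\square=\emptyset$.

(b) Suppose that $x\otimes\C$ is Hodge and $\mu\in\Lambda_x^\Q$. Mumford's construction for $q^\mu M$ gives an abelian scheme over $O_K[[q]][1/q]$. By (a), applied over $\C[[q]]$, its generic point lies in $\Sh$. Hence so does its specialization $A$ at $q=\pi$.

Conversely, suppose that $A$ lies in $\Sh$. After enlarging $K$, it gives an $O_K$-point of $\bar\cS$, which factors through a chart of \ref{mp}. So $\pi^\mu M$ comes from a point of a boundary mixed Shimura variety. By Lemma \ref{twist0}, there is $\eta_1\in\cH'\eta$ such that $x_1=(M,\lambda,\eta_1)$ is Hodge over $\C$ and $\mu\in\Lambda_{x_1}^\Q$. By the first half, $(A,\lambda,\eta_1)$ lies in $\Sh$. Since $\Sh\to\cA_{\cH'}$ is injective, $\eta_1\in\cH\eta$.
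\end{proof}

\section{Hodge triples in positive characteristic}\label{s3}

In this section $k$ has characteristic $p$, until Lemma \ref{twist}.

\subsection{Displays with $G$-structure}

The definitions in \ref{display} make sense over any algebraically closed $k'\supset k$. Put $W'=W(k')$.

\begin{lem}\label{adapted}
The $G$-adapted deformations do not depend on the chosen basis. They form a closed formal subscheme $\Spf W[[z_1,\dots,z_d]]$ of the deformation space of the $p$-divisible group, whose formation commutes with extension of $k$.
\end{lem}

\begin{proof}
Let $\mathfrak g=\Lie G_W$ and $\mathfrak u=\mathfrak g\cap\Hom(L_1,L_0)$. Then $\mathfrak u$ is a direct summand of rank $d$, and $1+\mathfrak u$ is the unipotent radical opposite to the stabilizer $P_\chi$ of $L_1$. The elements of $G(\WW(R))$ which preserve the Hodge filtration form the group
$$\Gamma(R)=(1+\mathfrak u\otimes\II(R))\,P_\chi(\WW(R)).$$
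An element $h\in\Gamma(R)$ is an isomorphism $\cP(h^{-1}b\,\Phi(h))\to\cP(b)$, where, in blocks for $L_1\oplus L_0$,
$$\Phi\begin{pmatrix}h_{11}&h_{10}\\ h_{01}&h_{00}\end{pmatrix}=\begin{pmatrix}\varphi h_{11}&\theta\,\varphi h_{10}\\ \varphi_1h_{01}&\varphi h_{00}\end{pmatrix}.$$
We have $\Phi(h)\in G(\WW(R))$. This is clear on the first factor of $\Gamma(R)$. On the second, it holds because conjugation by $\chi$ extends to an action of the monoid $\mathbb A^1$ on $P_\chi$. By smoothness, $\Gamma$ preserves surjections of Artin rings. This gives the independence of the basis.

Take a basis $e_1,\dots,e_d$ of $\mathfrak u$, and put $b(z)=(1+\sum[z_i]e_i)b_0$ for $z_i\in\mathfrak m_R$. We claim that every $b\in G(\WW(R))$ lifting $b_0$ can be transformed into some $b(z)$ by an element of $\Gamma(R)$ which is trivial over $k$.

We use induction on the length of $R$. Take a nonzero ideal $J$ with $\mathfrak m_RJ=0$. We may assume that $b=(1+\delta)b(z)$ with $\delta\in\mathfrak g\otimes\hat W(J)$. The ideal $\hat W(J)$ is killed by $\hat W(\mathfrak m_R)$ and by $\varphi$. It is the direct sum of $[J]$ and $\hat W(J)\cap\II(R)$. Extend $\varphi_1$ to it by zero on $[J]$; then $\varphi_1$ shifts the Witt coefficients down. Hence the operator
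$$\Psi(\xi)=\mathrm{Ad}(b_0)(\varphi_1\xi_{\mathfrak u})$$
on $\mathfrak g\otimes\hat W(J)$ is locally nilpotent, where $\xi_{\mathfrak u}$ is the $\mathfrak u$-component. So $1-\Psi$ is bijective. Since $\Psi$ kills the elements $\sum[j_i]e_i$ with $j_i\in J$, we can write
$$\delta=(1-\Psi)\xi+\sum[j_i]e_i,\qquad 1+\xi\in\Gamma(R).$$
Then $1+\xi$ transforms $b$ into $b(z+j)$. This proves the claim.

Now extend $(e_i)$ to a basis $e_1,\dots,e_{g^2}$ of $\Hom(L_1,L_0)$, and apply the claim to $\GL(L)$. The family $b(z_1,\dots,z_{g^2})$ induces all deformations. Since the deformation space is formally smooth of relative dimension $g^2$, this family is universal. The $G$-adapted locus is $z_{d+1}=\dots=z_{g^2}=0$.
\end{proof}

\subsection{The nondegenerate case}

\begin{prop}\label{interior}
Let $k'\supset k$ be algebraically closed, and let $y,y'\in\cS_\infty(k')$.

{\rm(1)} The completion of $\cS\otimes W'$ at $y$ is the space of $G$-adapted deformations of $A_y[p^\infty]$.

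{\rm(2)} A quasi-isogeny $A_y\to A_{y'}$ which carries $\tens_\ell(y)$ to $\tens_\ell(y')$ for one $\ell\ne p$ does so for all $\ell$, including $p$.

{\rm(3)} If $\cH'\supset\cH$ is small enough, $\cS\to\cA_{\cH'}$ is a closed immersion.

{\rm(4)} The assertion {\rm(K2)} holds over $k'$.
\end{prop}

\begin{proof}
(1) By (K1), the Serre--Tate theorem and Lemma \ref{adapted}, both spaces are formally smooth closed formal subschemes of relative dimension $d$ in the deformation space of $A_y[p^\infty]$. So it suffices to show that every lift of $y$ in $\cS(W')$ is $G$-adapted.

Let $\mathfrak M$ be the window over $\mathfrak S=W'[[u]]$, with respect to $u-p$, attached to the $p$-divisible group of the lift (\cite[Section 6]{Lau14}). It is obtained from the Tate module by Kisin's tensor functor (\cite[Theorem 2.12]{KMP}). Thus the \'etale tensors give Frobenius-invariant tensors on $\mathfrak M$, which reduce to $\tens_p(y)$ modulo $u$. With these tensors, $\mathfrak M$ is isomorphic to $(L\otimes\mathfrak S,\ts)$ by \cite[1.3.4]{Kis10}.

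The Hodge filtration of $\mathfrak M/(u-p)$ is a $W'$-point of $\check X$, since this is so on the generic fiber. We may therefore assume that it is $L_1\otimes W'$. The structure matrix of $\mathfrak M$ lies in $\GL(L\otimes\mathfrak S)$. It differs from the matrix of Frobenius by a value of $\varphi(\chi)$, so it lies in $G(\mathfrak S)$. The display of the lift is the base change of $\mathfrak M$ along $\mathfrak S\to\WW(W')$ (\cite[Theorem 6.6]{Lau14}). Its matrix is the image of this one, up to a unit scalar and the value of $\varphi(\chi)$ at a unit. Hence it lies in $G$.

(2) First let $k'=k$. Identify $A_y$ and $A_{y'}$ up to isogeny. By (K3), $I_y=I_{y'}$. Choose a maximal torus $T_0$ of this group. The embeddings of $T_0$ in $G$ defined by $\tens_\ell(y)$ and by $\tens_p(y)$ are geometrically conjugate, as one sees on a special point given by (K3). The same holds for $y'$. So the cocharacters allowed in (K3) are the same for $y$ and $y'$.

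Choose one of them. The two resulting special points have the same Hodge filtration on the isocrystal of $A_y$. Therefore the quasi-isogeny between their reductions lifts (\cite[3.15]{BO}). The lift matches the Betti tensors, since it matches their $\ell$-adic components. So it matches all the components.

For general $k'$, spread out the images of $y,y'$ in $\cS$ and the quasi-isogeny over a smooth connected affine $k$-scheme. The tensors correspond at all closed points, and hence everywhere.

(3) Suppose that $y,y'\in\cS_\infty(k)$ have the same triple. By (2) and (1), they have lifts to $W$ with the same triple. These lifts coincide in $\Sh$, so $y=y'$. Now the complements of the diagonal in the schemes $\cS\times_{\cA_{\cH'}}\cS$ are closed, by (K1), and decrease with $\cH'$. They stabilize. The stable value is empty, by what we have shown for all $v$ and by injectivity in characteristic $0$. A finite unramified morphism which is injective on geometric points is a closed immersion.

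(4) Spread out $y$ at level $\cH$, the target $A'$ of $f$, and $f$ itself, over a smooth connected affine $k$-scheme. Let $R\subset k'$ be the perfection of its coordinate ring. The scheme $\mathrm{Isom}(L\otimes W(R),\DD(A'))/G$ is affine, since $G$ is reductive (\cite[6.12]{CS}). The transported tensors give a section of it over $W(R)[1/p]$, which is integral over $W'$. As $W(R)[1/p]\cap W'=W(R)$, the section is integral over $W(R)$.

The condition on the Hodge filtration is closed, and the $\ell$-adic conditions are locally constant. So the transported tensors are integral at every closed point. By (K2), all the closed points lie in $\cS$, with the transported $\cH$-level structure. By (3), so does the whole family.
\end{proof}

From now on $\cH'$ is as in (3), so that points of $\cS_\infty$ are determined by their triples.

\subsection{The degenerate case}

\begin{para}
Let $k'$ be an algebraic closure of $k((q))$, and fix a compatible system of roots of $q$. Let $R$ be $k$ or $O_K$, and put $R'=R\otimes_WW'$. The Teichm\"uller map gives an injection $R[[q]]\to R'$ which sends $q$ to the unit $[q]$.

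Let $x$ be a normalized triple over $R$, and let $\mu\in\Sym(Y)$ be positive definite. Mumford's construction for $q^\mu M$ gives a principally polarized abelian scheme over $R[[q]][1/q]$, with the same torsion as $q^\mu M$ (\cite[III.7]{FC}). Pull it back to $R'$. The roots $[q^{1/n}]$ identify its $n$-torsion with $M[n]\otimes R'$, \emph{for all $n\geq1$}. We obtain a normalized triple $\Theta_\mu(x)$ over $R'$, which is an abelian scheme with $p$-divisible group $M[p^\infty]\otimes R'$.

The construction commutes with reduction from $O_K$ to $k$. Over $k$, it is functorial for quasi-isogenies which match the operators $N_\mu$.
\end{para}

\begin{lem}\label{theta}
Let $x$ be a normalized triple over $O_K$, and let $\mu\in\Lambda_x^\Q\cap\Sym(Y)$ be positive definite. Then $x\otimes\C$ is Hodge if and only if $\Theta_\mu(x)$ lies in $\cS_\infty$. In this case the $p$-adic tensors of $x$ are Galois invariant, and the tensors of $x$ and $\Theta_\mu(x)$ correspond in all $\ell$-adic and crystalline realizations.
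\end{lem}

\begin{proof}
Put $K'=K\otimes_WW'$. The generic fiber of $\Theta_\mu(x)$ and the abelian variety over $\C((q))$ uniformized by $q^\mu M_\C$ are both base changes of one abelian variety over the fraction field of $O_K[[q]]$. So the equivalence and the matching of \'etale tensors follow from Proposition \ref{valuative} (a) and the closedness of $\cS$ in $\cA_{\cH'}$.

The absolute Galois group of $K'$ surjects onto that of $K$, which gives the invariance. The crystalline comparison for $p$-divisible groups commutes with base change.
\end{proof}

\begin{prop}\label{key}
A normalized triple $x$ over $k$ is Hodge if and only if it has a lift over some $O_K$ with Hodge generic fiber. In this case:

{\rm(1)} the tensors in {\rm\ref{hodgep}} are independent of the choices;

{\rm(2)} the Hodge deformations of $x$ form a closed formal subscheme $D_x\cong\Spf W[[z_1,\dots,z_d]]$ of $\Def(x)$;

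{\rm(3)} a lift of $x$ over $O_K$ has Hodge generic fiber if and only if it lies in $D_x$.
\end{prop}

\begin{proof}
\emph{Step 1.} Suppose that $x$ is Hodge. After changing the lattice in the special triple, we have a quasi-isogeny $f\colon x_1\to x$, where $x_1$ is the reduction of a triple with Hodge generic fiber. Choose positive definite integral forms $\mu_1\in\Lambda_{x_1}^\Q$ and $\mu\in\Lambda_x^\Q$ which correspond under $f$.

By Lemma \ref{theta}, $\Theta_{\mu_1}(x_1)$ lies in $\cS_\infty(k')$. By Proposition \ref{interior} (4) and (2), so does $y=\Theta_\mu(x)$, and $\tens(y)$ is the family of transported tensors. Two choices of $(x_1,f)$ can be treated with the same $\mu$, and $y$ depends only on $x$ and $\mu$. This proves (1).

Let $D$ be the space of $G$-adapted deformations of $M[p^\infty]$. By Lemma \ref{adapted} and Proposition \ref{interior} (1), $D\hat\otimes W'$ is the completion of $\cS\otimes W'$ at $y$. So the polarization lifts over $D\hat\otimes W'$, and hence over $D$. By the Serre--Tate theorem for $1$-motifs (\cite{BM}), $D$ is a closed formal subscheme of $\Def(x)$. This proves (2).

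If $\tilde x$ lifts $x$ over $O_K$, then $\Theta_\mu(\tilde x)$ is the lift of $y$ with $p$-divisible group $\tilde M[p^\infty]\otimes O_{K'}$. It lies in $\cS$ exactly when $\tilde x\in D$. Lemma \ref{theta} gives (3). In particular, $x$ has a lift with Hodge generic fiber.

\emph{Step 2.} Conversely, let $\tilde x$ be such a lift of $x$, and fix a positive definite $\mu\in\Lambda_x$. Then $y=\Theta_\mu(x)$ lies in $\cS_\infty(k')$. The tensors of $\tilde x$ are integral on $x$, because they are so on $y$ and integrality descends from $k'$ to $k$.

It suffices to find a quasi-isogeny of triples between $x$ and the reduction of a special $G$-triple. Indeed, by Lemma \ref{theta} and Proposition \ref{interior} (2), it will automatically match all the tensors.

Since $k$-points of semiabelian varieties are torsion, there is a quasi-isogeny
$$\iota\colon M\to\gr M=[Y\to0]\oplus B\oplus\cT$$
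which is the identity on graded pieces. On Tate modules it is the splitting by Frobenius weights, so it respects the polarizations.

We claim that a power of Frobenius fixes $\eta^{-1}(\ts)$. The image of $y$ in $\cA_{\cH'}$ is defined over $\mathbb F_r((q^{1/n}))$ for some $r$ and $n$. By Proposition \ref{interior} (3), so is its image in $\cS$. Take an automorphism of $k'$ which acts on $k((q))$ by the $r$-th power on coefficients and fixes the chosen roots of $q$. It fixes the tensors of $y$, and acts on $V^\square M$ as Frobenius. This proves the claim. Consequently $\iota$ carries $\eta^{-1}(\ts)$ to its image in the graded piece of weight $0$.

\emph{Step 3.} Use $\beta$ to identify $H_1(\tilde M_\C,\Q)$ with $V$, and put $N=N_\mu\in\Lie G$. The weight filtration is $\operatorname{Im}N\subset\operatorname{Ker}N\subset V$. By the Jacobson--Morozov theorem, it is split by a cocharacter $w$ of $G$ over $\Q$, with weights $1,0,-1$ on
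$$V=V_0\oplus V_{-1}\oplus V_{-2}.$$
This gives a similitude $\beta_{\gr}\colon H_1(\gr\tilde M_\C,\Q)\to V$. Since $w$ fixes $\ts$, Step 2 shows that $\eta\iota^{-1}\beta_{\gr}^{-1}\in G(\Qs)$.

The Hodge filtration of $\gr\tilde M$ is $\Fil^0_{\gr}=\lim_{r\to\infty}w(r)\Fil^0$. For $a>0$,
$$\exp(iaN)\Fil^0_{\gr}=\lim_{r\to\infty}w(r)\exp(ir^2aN)\Fil^0.$$
The left side lies in $X'$, and $X$ is closed in $X'$. So it lies in $X$. Thus $(\gr\tilde M,\lambda,\eta\iota^{-1})$ is a $G$-triple whose reduction is quasi-isogenous to $x$. If $B=0$, it is special.

\emph{Step 4.} Suppose that $B\ne0$. The homomorphism $h$ defining the split mixed Hodge structure fixes $\ts$, centralizes $w$ and is trivial on $V_0$. The centralizer of $w$ in $G$ is unramified at $p$. So is the identity component of its normal subgroup acting trivially on $V_0$. Inside the latter, choose a minimal connected reductive $\Q$-subgroup $G_1$ which is unramified at $p$ and through which $h$ factors over $\R$.

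The group $G_1$ acts on $V_{-2}$ by the multiplier, and so acts faithfully on $V_{-1}$. By minimality, $h$ is nontrivial on every $\Q$-simple factor of $G_1^{\rm ad}$. Hence $(G_1,G_1(\R)h)$ is a Shimura datum of Hodge type. The abelian variety $\tilde B$ defines a point of its Shimura variety. It has good reduction, so this point specializes to the integral canonical model at a hyperspecial level.

Apply (K3) to $G_1$. We get a polarized CM abelian variety $(B',\lambda')$, a similitude $\beta_1\colon H_1(B',\Q)\to V_{-1}$, and a quasi-isogeny $f\colon B\to B'_k$. They satisfy:
\begin{itemize}
\item the Hodge structure of $B'$ is $\gamma h\gamma^{-1}$, with $\gamma\in G_1(\R)$;
\item $\beta_1f\beta_{\gr}^{-1}\in G_1(\Qs)$;
\item $f^*\lambda'=e\lambda$, with $e\in\Q_{>0}$.
\end{itemize}
By real approximation, we may assume that $\gamma$ lies in the identity component.

Put $M'=[Y\to0]\oplus B'\oplus\cT$ and $f'=(1,f,e)\colon\gr M\to M'_k$. Extend $\beta_1$ to a similitude $\beta'$, equal to $\beta_{\gr}$ on $Y$. On the realization of $\cT$, it is a positive multiple of $\beta_{\gr}$. The similitude $\beta'f'\beta_{\gr}^{-1}$ is trivial on $V_0$ and induces an element of $G_1$ on $V_{-1}$. So it belongs to $G_1(\Qs)$. The Hodge filtration of $M'$ is $\gamma\Fil^0_{\gr}$, and both $\beta'N_\mu\beta'^{-1}$ and $\gamma N\gamma^{-1}$ are positive multiples of $N$. Hence \ref{Gtriple} (ii) holds for $M'$. Therefore $M'$, with $\eta(f'\iota)^{-1}$, is the required special $G$-triple.
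\end{proof}

\begin{lem}\label{twist}
Let $x$ be a Hodge triple over an Artin ring $R$, of any residue characteristic. Then $c^\mu x$ is Hodge for all $c\in R^\times$ and $\mu\in\Lambda_x^\Q\cap\Sym(Y)$.
\end{lem}

\begin{proof}
Over $\C$, this follows from Lemma \ref{twist0}, since twisting moves $\Fil^0$ by an element of $G(R)$.

In characteristic $p$, let $x_0$ and $c_0$ be the reductions. Twisting defines a morphism from the product of $D_{x_0}$ and the completion of $\mathbb G_m$ at $c_0$ to $\Def(c_0^\mu x_0)$. By Lemma \ref{twist0}, it sends $O_K$-points to lifts with Hodge generic fiber. By Proposition \ref{key}, the triple $c_0^\mu x_0$ is Hodge and these points land in $D_{c_0^\mu x_0}$. They are schematically dense, since the source is formally smooth over $W$.
\end{proof}

\section{Proofs of the main theorems}\label{s4}

Write $\bar F=\bar F_\cH$, $\bar F_\Sigma=\bar F_{\cH,\Sigma}$ and $\bar\cA=\bar\cA_{\cH'}$. The locus where the log structure is trivial is called the \emph{interior} and is marked by ${}^\circ$. Completions are taken after base change to $W$.

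\subsection{An atlas}

\begin{para}\label{curves}
Let $R$ be a complete noetherian local $W$-algebra with residue field $k$, an fs log structure and an object of $\bar\cA_\cH$. A chart $\rho$ which is neat at the closed point gives a morphism $x_\rho\colon\Spf R\to\Def(x)$, where $x$ is the closed fiber.

A \emph{test curve} is a local homomorphism $R\to\cV$ of $W$-algebras, with $\cV$ as in Proposition \ref{valuative}, whose generic point lies in the interior. If $R$ is reduced and $W$-flat with dense interior, the test curves are schematically dense. By \ref{siegel}, Propositions \ref{valuative} and \ref{key}, and Lemma \ref{twist}, we have:

$(*)$ \emph{The generic point of a test curve lies in $\Sh$ if and only if $x$ is Hodge and the curve maps into $x_\rho^{-1}(D_x)$.}
\end{para}

\begin{lem}\label{extend}
Let $T$ be log smooth over $O$, and let $T\to\bar\cA$ be a morphism which sends $T^\circ$ into $\cS$. Then it lifts to $T\to\bar F$, extending the $\cH$-level structure on $T^\circ$.
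\end{lem}

\begin{proof}
Since $T$ is log regular, the fundamental group of each component of $T^\circ$ surjects onto the log fundamental group of the corresponding component of $T$. So the level structure extends. Now apply $(*)$ to the completed local rings of $T$.
\end{proof}

\begin{para}
Let $U\to\bar\cA$ be representable and log \'etale, with $U$ an affine fs log scheme of finite type over $O$. Let $Z'_U$ be the normalization of the closure of $U^\circ\times_{\bar\cA}\cS$ in $U$, with the inverse image log structure. This closure is flat of pure relative dimension $d$ over $O$.

Let $Z_U\subset Z'_U$ be the open set where $Z'_U$ is log smooth over $O$. Lemma \ref{extend} gives a morphism $Z_U\to\bar F$.
\end{para}

\begin{prop}\label{atlas}
{\rm(1)} Let $u$ be a strict log point of $U$. Suppose that its $\cH'$-level structure is refined by an $\cH$-level structure $\eta$ which makes it a point of $\bar F$. Then $(u,\eta)$ comes from a point $z$ of $Z_U$. The completion of $Z_U$ at $z$ is $x_\rho^{-1}(D_x)\subset\hat U_u$.

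{\rm(2)} The morphism $Z_U\to\bar F$ is representable and log \'etale.
\end{prop}

\begin{proof}
(1) Let $P=(M_U/\mathcal O_U^\times)_u$ and $\hat T_P=\Hom(P^\gp,\hat{\mathbb G}_m)$. Consider
$$\hat U_u\times\hat T_P\longrightarrow\Def(x)\times\Spf W[[P]],\qquad(f,c)\mapsto(x_{c\cdot f^*\rho},\ c\cdot f^*\rho).$$
This is an isomorphism. Indeed, a point of the target with values in an Artin ring $R$ consists of a deformation of $x$ and a local homomorphism $P\to R$. The homomorphism defines a log structure on $R$. By \ref{logav}, we obtain a deformation of $u\to\bar\cA$. By log \'etaleness it lifts uniquely to a morphism $f$ to $U$, which is strict. The given chart differs from $f^*\rho$ by a unique $c$.

Write $x_\rho^{-1}(D_x)=\Spf R_\eta$. By Lemma \ref{twist}, the isomorphism restricts to
\begin{equation}\label{product}
\Spf R_\eta\times\hat T_P\cong D_x\times\Spf W[[P]].
\end{equation}
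So $R_\eta$ is a normal domain, flat of relative dimension $d$ over $W$, with nonempty interior. By $(*)$, the scheme $\Spec R_\eta$ lies in the completion of the closure of $U^\circ\times_{\bar\cA}\cS$. By dimension, it is an irreducible component.

Normalization commutes with completion for excellent rings. Hence $R_\eta$ is the completed local ring of $Z'_U$ at a point $z$. By (\ref{product}), the morphism $Z'_U\to\Spec W[P]$, extended equivariantly to $Z'_U\times\Hom(P^\gp,\mathbb G_m)$, is smooth at $(z,1)$. This means that $Z'_U$ is log smooth at $z$. The level structure at $z$ is $\eta$, as one checks on a test curve.

(2) For $T\to\bar F$, the product $Z_U\times_{\bar F}T$ is the locus in $Z_U\times_{\bar\cA}T$ where two $\cH$-level structures agree. This locus is open and closed, so it is representable and locally of finite type over $T$.

Let $z'$ be any $k$-point of $Z_U$, with image $(u,\eta)$. Its completion is the normalization of a component of the completed closure, and it maps into $\Spf R_\eta$. So it equals $\Spf R_\eta$. By Lemma \ref{twist}, an Artin point of $\hat U_u$, with the level structure $\eta$, belongs to $\bar F$ exactly when it factors through $\Spf R_\eta$. Thus the unique lifting property of $U\to\bar\cA$ for Artin points passes to $Z_U\to\bar F$. This proves log \'etaleness.
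\end{proof}

\begin{prop}\label{cover}
The morphism $\coprod_UZ_U\to\bar F$ is a surjection of \'etale sheaves.
\end{prop}

\begin{proof}
Let $t\to\bar F$ be a log point, and write $\bar M$ for characteristic monoids. By \ref{siegel}, the morphism $t\to\bar\cA$ lifts to some $U_0$. We may assume that $U_0$ has a chart $P$ which is neat at the image of $t$.

Let $P_1\subset P^\gp$ be the inverse image of $\bar M_t$, and put $U=U_0\times_{\Z[P]}\Z[P_1]$. Then $U$ is log \'etale over $U_0$, and $t$ lifts to $U$. At the image $u$ of $t$, the map $\bar M_u^\gp\to\bar M_t^\gp$ is injective. So the monodromy at $u$ lies in $\Lambda_x^\Q\otimes\bar M_u^\gp$. It also respects the $\cH'$-level structure, and $\cH'\cap G(\Qs)=\cH$. Hence it lies in $\Lambda_x\otimes\bar M_u^\gp$.

The $\cH$-level structure of $t$ therefore descends to $u$. The resulting object is in $\bar F$, by Lemma \ref{twist}. By Proposition \ref{atlas} (1), the point $t$ lifts to $Z_U$.

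Now let $T\to\bar F$ be given, and let $t$ be a strict log point of $T$. The log \'etale morphism $Z_U\times_{\bar F}T\to T$ has a section over $t$. At the image of this section, the map of characteristic monoids has a retraction and has finite cokernel on the groups. So it is bijective. The morphism is thus strict and \'etale there, and has a section over an \'etale neighborhood of $t$.
\end{proof}

\begin{para}\label{second}
We have shown that $\bar F$ is a log smooth log algebraic space in the second sense. The equality of two $\cH$-level structures is an open and closed condition. So the diagonal of $\bar F$, like that of $\bar\cA$, is represented by finite morphisms.

The nondegenerate part of $\bar F$ is $\cS$. Indeed, $\cS$ maps to it by Lemma \ref{extend}. Conversely, Hodge Artin points with $Y=0$ lie in $\cS$, by \ref{Gtriple} and Proposition \ref{key}, and $\cS$ is closed in $\cA_{\cH'}$.
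\end{para}

\subsection{Fans and properness}

\begin{para}
The morphism $\bar F_\Sigma\to\bar F$ is represented by log modifications. Indeed, near a point with neat chart $P$, pull back $\Sigma(Y,\kappa)$ by the monodromy map $\Hom(P,\R_{\ge0})\to C(Y,\kappa)$. By \ref{fans} (i), this is a finite subdivision. By \ref{fans} (iii), the associated log modification imposes the required condition at all nearby points.

Put $Z=\coprod_UZ_U\times_{\bar F}\bar F_\Sigma$. This is log smooth, and $Z\to\bar F_\Sigma$ is a representable, log \'etale surjection.

For an object of $\bar F_\Sigma$ over a log point $t$, let $\sigma$ be the smallest cone of $\Sigma(Y,\kappa)$ containing its monodromy cone. Put $P_\sigma=\Hom(\sigma\cap\Lambda(Y,\kappa),\N)$. The monodromy defines a local homomorphism $\phi_t\colon P_\sigma\to\bar M_t$. We call the object \emph{minimal} if $\phi_t$ is bijective. The cone $\sigma$ does not change under pullback of log points.
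\end{para}

\begin{lem}\label{minimal}
In the following, morphisms of log points are the identity on $k$.

{\rm(1)} Every object over a log point is the pullback of a minimal one.

{\rm(2)} Let $w\to z$ and $w\to t$ be morphisms of log points over $\bar F_\Sigma$, with $z$ minimal. Then $w\to z$ factors through a morphism $t\to z$ over $\bar F_\Sigma$.

{\rm(3)} A minimal log point has no nontrivial automorphism over $\bar F_\Sigma$.
\end{lem}

\begin{proof}
(1) Keep the triple $x_\rho$, and use the tautological pairing with values in $P_\sigma^\gp$. It satisfies the positivity in \ref{logav}, because $\sigma$ consists of semidefinite forms and contains a definite one.

(2) The lifts of $\phi_t$ to a homomorphism $M_z\to M_t$ form a torsor under $\Hom(P_\sigma^\gp,k^\times)$. Exactly one of them is compatible with the maps to $M_w$. It gives two objects over $t$ with the same monodromy and the same pullback to $w$. Pullback twists $x_\rho$ by an element which depends only on the monodromy. So the two objects are isomorphic.

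(3) Such an automorphism induces automorphisms of $Y$ and of $(B,\lambda)$. Both have finite order; on $Y$, this is because $\sigma$ is preserved, and with it the definite form which is the sum of its primitive generators. The induced map on the Tate module lies in $\cH$, and its eigenvalues are roots of unity independent of $\ell$. By neatness, the automorphisms of $Y$, $B$ and $\cT$ are trivial. So is that of $\cG$.

The automorphism of the log point is therefore trivial on $P_\sigma$. It is given by an element $c\in\Lambda_\sigma\otimes k^\times$, where $\Lambda_\sigma=\Lambda(Y,\kappa)\cap\R\sigma$. Since the periods are unchanged, $c$ vanishes in $\Sym(Y)\otimes k^\times$. Hence $c=n\mu\otimes\zeta$, where $n$ is prime to $\square$, $\zeta$ is a primitive $n$-th root of unity, $\mu\in\Sym(Y)$ and $n\mu\in\Lambda_\sigma$. Modulo $\cH$, this acts on the Tate module as $\exp(N_\mu)$, for a suitable trivialization of the Tate twist. The level structure is preserved, so $\mu\in\Lambda_\sigma$ and $c=1$.
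\end{proof}

\begin{para}
\emph{Representability of $\bar F_\Sigma$.}
The minimal points form an open set $Z^{\min}\subset Z$. Indeed, near such a point $P_\sigma$ is a chart. The nearby points correspond to faces of $\sigma$, and they are minimal by \ref{fans} (iii).

The morphism $Z^{\min}\to\bar F_\Sigma$ is strict. To see this, let $T\to\bar F_\Sigma$ be given, and let $w$ be a strict log point of $Z^{\min}\times_{\bar F_\Sigma}T$, with images $z$ and $t$. Lemma \ref{minimal} (2) gives a morphism from $t$ to this fiber product. It provides an inverse to $\bar M_t\to\bar M_w$.

The morphism is also surjective. By Lemma \ref{minimal} (1), it is enough to lift a minimal log point. Lift it to $Z$, with image $z$. Then $\phi_z\colon P_\sigma\to\bar M_z$ has a retraction. Let $z\to z_0$ be given by Lemma \ref{minimal} (1). The space $Z\times_{\bar F_\Sigma}z_0$ is log \'etale over $z_0$, so its characteristic monoids have rank at most that of $P_\sigma$. The monoid $\bar M_z$ is a retract of one of them. Hence $\phi_z$ is bijective, and $z\in Z^{\min}$.

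Thus $Z^{\min}\times_{\bar F_\Sigma}Z^{\min}$ is a strict \'etale groupoid over $Z^{\min}$. By Lemma \ref{minimal} (3), its underlying groupoid has trivial stabilizers, so it is an \'etale equivalence relation. The quotient algebraic space, with the descended log structure, represents $\bar F_\Sigma$. It is log smooth, and it is separated by \ref{second}. Its interior is $\cS$, which is dense.
\end{para}

\begin{para}
\emph{Properness and comparison.}
By \ref{mp} and Lemma \ref{extend}, we have a morphism $\bar\cS\to\bar F$. The log modification $\bar\cS\times_{\bar F}\bar F_\Sigma$ of $\bar\cS$ is proper over $O$. Its image in the separated space $\bar F_\Sigma$ is closed and contains $\cS$, so it is everything. Hence $\bar F_\Sigma$ is proper. Since compatible families exist, $\bar F$ is proper as well.

Finally, let $\Sigma$ be induced by $\Sigma'$. Then $\bar\cS\to\bar F$ factors through $\bar F_\Sigma$. Conversely, $\bar F_\Sigma$ is normal and maps to $\bar\cA_{\cH',\Sigma'}$, so it maps to the normalization $\bar\cS$. The two morphisms are inverse to each other on $\cS$, and hence everywhere. Both log structures are those of the boundary, by log regularity. This completes the proofs of Theorems \ref{main1} and \ref{main2}.\qed
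\end{para}

\section{Complement}\label{s5}
\subsection{Algebraic cycles}

\begin{para}
In this section only, we \emph{assume} the Hodge conjecture for CM abelian varieties. A proof has been announced in \cite{OAI}. By \cite{Mi99}, it implies the strong form of the Tate conjecture for abelian varieties over finite fields. In particular, numerical equivalence agrees with homological equivalence in every realization, including the crystalline one.

Let $k$ have characteristic $p$. A $1$-motif $M$ over $k$ is canonically quasi-isogenous to $\gr M$, so it has a motive. The algebraic tensors on this motive form a $\Q$-vector space. For every prime $\ell$, its tensor product with $\Q_\ell$ injects into the $\ell$-adic (or crystalline) realization.

The condition on $\ker^1(\Q,G)$ below serves to exclude the locally trivial twists of $(V,\ts)$, which also appear in the PEL case.
\end{para}

\begin{prop}
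Assume the above conjecture, and assume that $\ker^1(\Q,G)$ is trivial. A normalized triple $x$ over $k$ is Hodge if and only if $\Lambda_x$ contains a positive definite form and $\eta^{-1}(\ts)$ is the realization of an integral family $\tens$ of algebraic tensors.
\end{prop}

\begin{proof}
Necessity follows from the conjecture, applied to a special triple.

For sufficiency, let $I$ be the stabilizer of $\tens$ in $\mathrm{Aut}_\Q(\gr M)$. For $\ell\notin\square$, Tate's theorem identifies $I\otimes\Q_\ell$ with the centralizer in $G$ of a semisimple Frobenius element. So a maximal torus $T_0\subset I$ has the same rank as $G$. It acts on the isocrystal and fixes $\tens_p$. By \cite[1.1.17]{KMS}, it has a cocharacter which is conjugate to $\chi$ and whose Galois average is the slope cocharacter.

As in the proof of \cite[2.2.3]{Kis17}, the resulting filtration is admissible. It defines a split polarized lift $\tilde M$ of $\gr M$ up to isogeny, with an action of $T_0$. The Hodge cocharacter of $\tilde M$ lies in $T_0$. So the abelian part is of CM type, and the $T_0$-invariant rational tensors are Hodge classes.

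Thus $\tens_\ell$ is a $\Q_\ell$-linear combination of Hodge classes. These classes specialize injectively to algebraic tensors, and $\tens$ is algebraic. It follows that $\tens$ is itself a family of Hodge classes on $\tilde M$.

The pair $(H_1(\tilde M_\C,\Q),\tens)$ is a form of $(V,\ts)$. It is trivial at every $\ell\ne p$, by $\eta$ and integrality. Its class at $p$ is the difference between the Kottwitz invariant of Frobenius and the class of $\chi$ (\cite{Win}). This vanishes by \ref{hodgep} (ii).

At the real place, take a positive definite $\mu\in\Lambda_x$. The filtration $\exp(iN_\mu)\Fil^0$ is a polarized Hodge structure with Hodge tensors $\tens$. Choose a complex isomorphism $\alpha$ with $(V,\ts)$, endowed with a point of $X$, which respects the Hodge decompositions and the polarizations. The two Hodge metrics are positive, so $a=\bar\alpha^{-1}\alpha$ is positive and self-adjoint. Its positive square root preserves the tensors, the polarization and the Hodge decomposition. Then $\alpha a^{-1/2}$ is a real isomorphism.

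Since $\ker^1(\Q,G)$ is trivial, there is a rational isomorphism $\beta$ carrying $\tens$ to $\ts$. It differs from the real isomorphism by an element of $G(\R)$, so it satisfies both conditions in \ref{Gtriple}. Hence $\tilde M$ gives a special $G$-triple, and $x$ is Hodge.
\end{proof}

\end{document}
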